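\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{The Liouville property of automaton groups of polynomial activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the conjecture of Amir, Angel and Vir\'ag that symmetric finitely supported random walks on automaton groups of activity degree at most $2$ are Liouville. It is true in degree $1$, even for symmetric measures with a finite second moment. It is false in degree $2$: on the quadratic mother group over at least three letters, every adapted measure with a finite first moment has a non-trivial Poisson boundary.
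\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a countable group $G$, and let $w_n=g_1\cdots g_n$ be the random walk with independent increments of law $\mu$. The bounded solutions of $f(g)=\sum_h f(gh)\mu(h)$ are described by the \emph{Poisson boundary} of $(G,\mu)$, the space of ergodic components of the time shift on sample paths. We call $\mu$ \emph{Liouville} if this space is trivial, and \emph{adapted} if its support generates $G$ as a group. When $\mu$ has finite Shannon entropy, the criterion of Derriennic and Kaimanovich--Vershik \cite{Der,KV} says that
\begin{equation}\label{eq:criterion}
\mu\text{ is Liouville}\iff H(w_n)=o(n).
\end{equation}

We study this property for groups acting on the tree $X^*$ of words over $X=\{0,\dots,m-1\}$. The \emph{section} $g|_v$ of an automorphism $g$ at a word $v$ is defined by $g(vz)=g(v)\,g|_v(z)$.

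\begin{defn}[Sidki \cite{Sid}]
An \emph{automaton group} is a group generated by a finite set $S$ of automorphisms of $X^*$ that is closed under taking sections. It has \emph{activity of degree at most $d$} if $|\{v\in X^n: s|_v\neq e\}|=O(n^d)$ for every $s\in S$. The degrees $0,1,2$ are called \emph{bounded}, \emph{linear} and \emph{quadratic}.
\end{defn}

Every automaton group of degree at most $d$ embeds in one of the \emph{mother groups} $M_{d,m}$, which are themselves automaton groups of degree $d$ (Subsection \ref{ss:mother}). Amir, Angel and Vir\'ag \cite{AAV1} conjectured a phase transition for symmetric finitely supported measures: the Liouville property should hold in degrees $d\le 2$, and fail on the mother groups of degree $d\geq3$. Degree $0$ was settled in \cite{AAMV} and the high degrees were treated in \cite{AV}. Degrees $1$ and $2$ remained open.

\subsection{Main results}

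Our first theorem proves the conjecture in degree $1$, for a larger class of measures.

\begin{thm}\label{thm:linear}
Let $G$ be an automaton group of at most linear activity, and let $\mu$ be a symmetric probability measure on $G$ with a finite second moment. Then $H(w_n)=O(n/\log\log n)$. In particular, $\mu$ is Liouville.
\end{thm}

Our second theorem disproves the conjecture in degree $2$.

\begin{thm}\label{thm:quadratic}
Let $d\ge2$ and $m\ge3$. Every adapted probability measure on $M_{d,m}$ with a finite first moment has a non-trivial Poisson boundary.
\end{thm}

Thus the transition occurs one degree earlier than predicted.

\begin{cor}\label{cor:threshold}
Let $m\ge3$, and let $\mu$ be a symmetric adapted probability measure on $M_{d,m}$ with a finite second moment. Then $\mu$ is Liouville if and only if $d\le1$.
\end{cor}

The groups $M_{2,m}$ are amenable, because their orbital Schreier graphs are recurrent \cite{AAV2,JNS}. The boundary in Theorem \ref{thm:quadratic} comes from a different Schreier graph. It is a local limit of the orbital one, it turns out to be transient, and it carries lamp configurations that stabilize. We leave two points open.

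\begin{question}
Is the space of limit configurations of Section \ref{s:proofs} the whole Poisson boundary? Is simple random walk on the binary group $M_{2,2}$ Liouville?
\end{question}

\subsection{Background}

The earlier results closest to ours are the following.
\begin{itemize}
\item[--] Bartholdi and Vir\'ag \cite{BV} found a Liouville walk on the Basilica group, and Bartholdi, Kaimanovich and Nekrashevych \cite{BKN} found one on the bounded mother groups. Amir, Angel and Vir\'ag \cite{AAV1} did the same for the linear mother groups. These proofs use specially chosen step distributions.
\item[--] Amir, Angel, Matte Bon and Vir\'ag \cite{AAMV} treated all symmetric finitely supported measures in degree $0$, by counting traverses in the Schreier graphs.
\item[--] Matte Bon, Nekrashevych and Zheng \cite{MNZ} treated symmetric measures with a finite second moment on contracting groups of conformal dimension less than $2$. This includes the \emph{contracting} groups of polynomial activity. Theorem \ref{thm:linear} does not assume contraction.
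\item[--] Amir and Vir\'ag \cite{AV} obtained positive speed on mother groups of degree at least $3$ from the transience of the orbital graphs. The resistance bounds of \cite{AAV2} rule out this approach in degree $2$.
\end{itemize}

The plan of our entropy estimate resembles that of Frisch and Silva \cite{FS} on wreath products (see also \cite{CFFT}). They recover $w_n$ from its projection to the base group at sparse times, together with the increments at the few unstable lamps. They also order their scales so that the price of an exceptional event is fixed before its frequency is sent to zero. We borrow their terminology and apply it to the wreath product decompositions of the sections of $w_n$. To show that exceptional events are rare we count traverses, as in \cite{AAMV,MNZ}.

Stabilizing lamps go back to \cite{KV}, and germs were used as lamps by Erschler \cite{Ers}. The resistance estimates in Section \ref{s:germs} use the idea, taken from \cite{AV}, of spreading a flow over many parallel copies of a smaller mother graph. The new ingredient in Theorem \ref{thm:quadratic} is the passage to germs of germs.

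\subsection{Sketch of the proofs}

Steps (1)--(3) give Theorem \ref{thm:linear}, and Steps (4)--(5) give Theorem \ref{thm:quadratic}.
\begin{enumerate}
\item We follow each $v\in X^k$ along the walk, and cut time whenever it travels between $0^k$ and the words with a non-zero last letter. There are $O(n/k)$ cuts in expectation.
\item The cuts split the section at $v$ into pieces. The \emph{coarse trajectory} records the action of each piece on $X^\ell$, at a price of $O(m^\ell)$ per piece.
\item It remains to reveal sections of the pieces at level $\ell$, which are our lamps. A stable lamp takes a bounded number of values. The unstable ones cost an additional $O(n/\ell)$ in total, uniformly in $k$. We choose first $\ell$, then $k$, then $n$.
\item In degree $2$, the group acts on pairs $(u,1z)$, to be read as the word $u0^N1z$ with $N=\infty$. It also acts on lamp configurations over these pairs, and each generator switches finitely many lamps.
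\item At least $k$ words $u\in X^k$ let the bounded mother group act on $z$. So spreading a flow over $u$ makes it cheap to move $z$, and spreading it over $z$ makes it cheap to move $u$. This gives transience, and hence stabilization.
\end{enumerate}

\subsection{Organization}
Section \ref{s:prelim} contains preliminaries. Steps (1)--(2) are carried out in Section \ref{s:coarse}, Step (3) in Section \ref{s:lamps}, and Steps (4)--(5) in Section \ref{s:germs}. The main theorems are proved in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Mother groups}\label{ss:mother}

Automorphisms act on the left, so that $(gh)|_v=g|_{h(v)}h|_v$. The \emph{support} of a word $v$ is the set of positions of its non-zero letters. Its \emph{depth} is the largest such position, or $0$ if there is none. We write $\bar v$ for $v$ with its zeros deleted.

Let $a$ be a word of length $j\ge0$ in non-zero letters, and let $\sigma,\rho\in\Sym(X)$ with $\rho(0)=0$. The automorphisms $\lambda_{a,\sigma}$ and $\beta_{a,\rho}$ fix $v$ unless $\bar v$ begins with $a$. In that case:
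\begin{itemize}
\item $\lambda_{a,\sigma}$ applies $\sigma$ to the letter immediately after the $j$-th non-zero letter of $v$ (to the first letter if $j=0$);
\item $\beta_{a,\rho}$ applies $\rho$ to the $(j+1)$-st non-zero letter of $v$.
\end{itemize}
If the letter in question does not exist, then $v$ is fixed. The mother group $M_{d,m}$ is generated by the finite symmetric set
\[
S_d=\{\lambda_{a,\sigma}:|a|\le d+1\}\cup\{\beta_{a,\rho}:|a|\le d\}.
\]
The words $a=1\cdots1$ suffice, since the other generators are conjugates of these.

\begin{thm}[\cite{AAV1}]\label{thm:embed}
Every automaton group of activity degree at most $d$ is isomorphic to a subgroup of $M_{d,m}$ for some $m$.
\end{thm}

A generator changes at most one letter of any word. Its sections at a non-empty word $v$ are
\begin{equation}\label{eq:sections}
\begin{aligned}
\lambda_{a,\sigma}|_v&=\lambda_{b,\sigma}&&\text{if }a=\bar vb\text{, and either }b\ne\varnothing\text{ or }v\text{ does not end in }0,\\
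\beta_{a,\rho}|_v&=\beta_{b,\rho}&&\text{if }a=\bar vb,
\end{aligned}
\end{equation}
and they are trivial in all other cases. We will use three groups:
\[
R=\{\lambda_{\varnothing,\sigma}\},\qquad
K=\langle\lambda_{x,\sigma},\beta_{\varnothing,\rho}: x\in X\setminus\{0\}\rangle,\qquad
\Gamma=\{g: g(0)=0,\ g|_0=g\}.
\]
The group $R$ is finite. So is $K$, since its elements act only on the first non-zero letter and the next one, by a rule independent of their position. Every generator outside $R$ lies in $\Gamma$. An element $g\in\Gamma$ satisfies $g(0^jz)=0^jg(z)$. It therefore preserves the set of words with a non-zero first letter, and is determined by its action on them.

\subsection{Entropy}

\begin{lem}\label{lem:string}
A random finite string $W$ over an alphabet of size $b$ satisfies $H(W)\le(\E|W|+1)\log(b+1)$.
\end{lem}
\begin{proof}
The weights $(b+1)^{-|w|-1}$ sum to $1$ over all strings $w$. Apply Gibbs' inequality.
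\end{proof}

\subsection{Energy and traverses}\label{ss:traverses}

Let $G$ be generated by a finite symmetric set $S$ and act on a countable set $V$. The \emph{energy} of $f:V\to\mathbb R$ is
\[
\En(f)=\sum_{s\in S}\sum_{v\in V}(f(sv)-f(v))^2 .
\]
The product $\gamma_n=g_n\cdots g_1$ has the same law as $w_n$. Fix a geodesic word for each element of $G$. Substituting these words for the increments gives
\[
\gamma_n=s_T\cdots s_1,\qquad T=|g_1|+\dots+|g_n|.
\]
The \emph{path} of $v\in V$ is $v_t=s_t\cdots s_1v$, $0\le t\le T$. For disjoint $A,B\subseteq V$, its number of \emph{traverses} is the largest number of time intervals with disjoint interiors such that the path is in $A$ at one endpoint and in $B$ at the other.

The next lemma is a version of the traverse bounds in \cite{AAMV,MNZ}. We prove it with the martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lem}\label{lem:traverse}
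Suppose that $V$ is finite and that $\mu$ is symmetric. Let $f=0$ on $A$ and $f=1$ on $B$. Then the expected number of traverses, summed over all $v\in V$, is at most $140\,n\,\E(|g_1|^2)\,\En(f)$.
\end{lem}
\begin{proof}
Choose $v$ uniformly and independently of the increments. Then $Z_i=\gamma_iv$ is a stationary reversible chain. Let $P$ be its transition operator, and put
\[
F=\tfrac12(f+Pf),\qquad \kappa=\E(|g_1|^2)\En(f)/|V|.
\]
Split the path into $n$ segments, one for each increment, and let $V_i$ be the total variation of $f$ on the $i$-th one. By Cauchy--Schwarz, and since each $s_t$ permutes $V$, we have $\E V_i^2\le\kappa$. Put $U_i=V_i+|f-F|(Z_i)$. Jensen's inequality gives $\E(f-Pf)^2(Z_i)\le\kappa$, so $\E U_i^2\le3\kappa$. On the $i$-th segment, $f$ stays within $U_i$ of $F(Z_i)$.

At most $V_i+2$ traverses have an endpoint in the $i$-th segment. If $U_i\ge1/4$, this number is at most $36U_i^2$. Such segments thus account for at most $108n\kappa$ traverses in expectation.

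The other traverses give disjoint intervals $(i,j]$ with $|F(Z_j)-F(Z_i)|\ge1/2$. Write
\[
2F(Z_r)-2F(Z_{r-1})=\big[f(Z_r)-Pf(Z_{r-1})\big]-\big[f(Z_{r-1})-Pf(Z_r)\big].
\]
The first brackets are martingale differences. By reversibility, so are the second ones in reversed time. All have variance at most $\kappa$. On each of our intervals, one of the two martingales moves by at least $1/2$.

For each martingale, consider the successive stopping times at which it is at distance at least $1/4$ from its value at the previous one. A move of size $1/2$ contains such a time. By orthogonality of martingale increments, there are at most $16n\kappa$ such times in expectation. The total is at most $140n\kappa$, and we multiply by $|V|$.
\end{proof}

\section{Setup and the coarse trajectory}\label{s:coarse}

In this section and the next, $G=M_{1,m}$, $S=S_1$, and $\mu$ is symmetric with a finite second moment. The letter $C$ denotes constants that depend only on $m$ and $\mu$. We keep the notation of Subsection \ref{ss:traverses}.

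\subsection{Changes of depth are rare}

Let $\tau_n(j,N)$ be the number of traverses between the words of depth at most $j$ and those of depth $N$, summed over all starting points in $X^N$.

\begin{prop}\label{prop:depth}
For $j\geq 0$ and $N\ge j+2$ we have $\E\,\tau_n(j,N)\le Cn/(N-j)$.
\end{prop}

It is essential that $C$ does not depend on $j$. Resistance bounds of this kind are obtained in \cite{AAV2} by a weighted Nash-Williams criterion. We give a direct proof, with a smoothed version of the depth.

\begin{proof}
Let $L=2m$ and $\chi(t)=\min(t/L,1)$. Define $\phi$ on finite sets of positive integers by $\phi(\varnothing)=0$ and
\[
\phi(P\cup\{i\})=i+\chi(i-\phi(P))\qquad\text{for } i>\max P,
\]
where $\max\varnothing=0$. By induction, $\max P\le\phi(P)\le\max P+1$. We regard $\phi$ as a function on words through their supports.

\smallskip
\noindent\textbf{Claim.} \emph{For each $p$, the sum of $(\phi(sv)-\phi(v))^2$ over the pairs $(s,v)\in S\times X^N$ for which the larger of the depths of $v$ and $sv$ equals $p$ is at most $C$.}
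\smallskip

If the supports of $v$ and $sv$ differ, they have the form $P\cup Q$ and $P\cup\{i\}\cup Q$, where
\[
\max P=i-1,\qquad |P|\le2,\qquad Q=\{q_1<\dots<q_r\},\qquad q_0:=i<q_1 ,
\]
and $r\geq0$. Let $\Delta_t$ be the absolute difference of the values of $\phi$ on these two sets truncated at $q_t$. Then $\Delta_0\le2$.

If $P=\{i',i-1\}$ with $i'\le i-2-L$, then $\phi(P)=i=\phi(P\cup\{i\})$. Hence, for given $i$, at most $L+1$ sets $P$ have $\Delta_0\ne0$.

Next, $\Delta_t\le\Delta_{t-1}/L$, because $\chi$ is $1/L$-Lipschitz. Moreover $\Delta_t=0$ if $q_t-q_{t-1}>L$, because both values of $\chi$ are then $1$. So for given $r$ and $q_r=p$, at most $(L+1)L^r$ triples $(P,i,Q)$ contribute. Each corresponds to at most $2|S|m^{r+3}$ pairs $(s,v)$. The sum in the claim is therefore at most
\[
\sum_{r\ge0}(L+1)L^r\cdot2|S|m^{r+3}\cdot4L^{-2r}=16|S|(L+1)m^3,
\]
as required.

Now let $f$ be the function $(\phi-j-1)/(N-j-1)$ truncated to $[0,1]$. It vanishes at depth at most $j$ and equals $1$ at depth $N$. Only the values $j<p\le N$ contribute to its energy, so $\En(f)\le C(N-j)/(N-j-1)^2$. We conclude by Lemma \ref{lem:traverse}.
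\end{proof}

\subsection{The coarse trajectory}

Fix $k\ge2$ and $\ell\ge3$. For $v\in X^k$, partition $\{0,\dots,T-1\}$, from left to right, into maximal intervals during which the path $v_t$ does not visit both $0^k$ and a word of depth $k$. Call such an interval \emph{inner} if the path visits $0^k$ during it, and \emph{outer} otherwise. The \emph{piece} associated with an interval $J=[a,b]$ is
\[
\gamma_{v,J}=s_{b+1}|_{v_b}\cdots s_{a+1}|_{v_a}.
\]
The section $\gamma_n|_v$ is the ordered product of its pieces.

\begin{defn}
The \emph{coarse trajectory} $\mathcal P_n$ consists of the action of $\gamma_n$ on $X^k$ and, for each $v\in X^k$, a list with one entry for each interval $J$, in chronological order. The entry records whether $J$ is inner or outer, and the action of $\gamma_{v,J}$ on $X^\ell$. The endpoints of $J$ are not recorded.
\end{defn}

\begin{lem}\label{lem:coarse}
Let $\mathcal N_n$ be the total number of pieces. Then
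\[
\E\,\mathcal N_n\le m^k+Cn/k\qquad\text{and}\qquad H(\mathcal P_n)\le C\big(m^{k+\ell}+nm^\ell/k\big).
\]
\end{lem}
\begin{proof}
Each interval except the last, once extended by one instant, contains a traverse between depth $0$ and depth $k$. Hence $\mathcal N_n\le m^k+\tau_n(0,k)$, and Proposition \ref{prop:depth} gives the first bound.

The action of an automorphism on $X^j$ is given by fewer than $m^j$ elements of $\Sym(X)$. So $\mathcal P_n$ can be written, with separators, as a string of length at most $2m^k+m^\ell\mathcal N_n$ over an alphabet depending only on $m$. Apply Lemma \ref{lem:string}.
\end{proof}

\section{Entropy of the lamps}\label{s:lamps}

Each piece is an element of the wreath product $G^{X^\ell}\rtimes\Sym(X^\ell)$, and $\mathcal P_n$ contains its projection to the base group. We now reveal enough of its other coordinates.

\begin{defn}
A \emph{lamp} is a triple $(v,J,z)$, where $J$ is an interval of $v\in X^k$ and $z\in X^\ell$. If $J$ is inner, we require the first letter of $z$ to be non-zero. The \emph{value} of the lamp is $\gamma_{v,J}|_z$. We denote by $\Lambda_n$ the list of all values, in lexicographic order of the triples.
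\end{defn}

\begin{lem}\label{lem:pin}
The pair $(\mathcal P_n,\Lambda_n)$ determines $\gamma_n$.
\end{lem}
\begin{proof}
The coarse trajectory tells us which entries of $\Lambda_n$ belong to which piece. For an outer piece we then know the action on $X^\ell$ and all sections at that level, so we know the piece.

During an inner interval the word $v_t$ ends in $0$. By \eqref{eq:sections}, every factor of the piece lies in $\Gamma$. The piece is thus determined by its action on words with a non-zero first letter, which we know.

Multiplying the pieces gives $\gamma_n|_v$ for all $v\in X^k$. Together with the action on $X^k$, this gives $\gamma_n$.
\end{proof}

\begin{prop}\label{prop:lamps}
We have $H(\Lambda_n)\le C\big(m^{k+\ell}+nm^\ell/k+n/\ell\big)$.
\end{prop}
\begin{proof}
Consider a lamp $(v,J,z)$ with $J=[a,b]$. Let $x_t$ be the path in $X^{k+\ell}$ with $x_a=v_az$. The value of the lamp is the ordered product of the sections $s_{t+1}|_{x_t}$, $t\in J$.

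For $t\in J$, the word $x_t$ has a non-zero letter among its first $k+1$ letters. If $J$ is outer, this holds because $v_t\neq0^k$. If $J$ is inner, the last $\ell$ letters are moved by elements of $\Gamma$, so the $(k+1)$-st letter stays non-zero. By \eqref{eq:sections}, there are three cases.
\begin{itemize}
\item If $x_t$ has depth at most $k+1$, then it has a non-zero letter and ends in $0$. Hence $s_{t+1}|_{x_t}\in K$.
\item If $x_t$ has depth $k+\ell$, then it has at least two non-zero letters. Hence $s_{t+1}|_{x_t}\in R$.
\item Otherwise $x_t$ has at least two non-zero letters and ends in $0$. Hence $s_{t+1}|_{x_t}=e$.
\end{itemize}

Let $u(v,J,z)$ be the number of traverses of $x_t$ during $J$ between depth at most $k+1$ and depth $k+\ell$. The unstable lamps of the sketch are those with $u(v,J,z)>0$. After merging consecutive factors from the same group, the value of the lamp is a product of at most $1+u(v,J,z)$ elements of the finite set $K\cup R$.

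Distinct lamps correspond either to distinct paths in $X^{k+\ell}$ or to disjoint time intervals. Therefore
\[
\sum_{(v,J,z)}u(v,J,z)\le\tau_n(k+1,k+\ell).
\]
So $\Lambda_n$ is encoded by a string over $K\cup R$ and one separator, of length at most $2m^\ell\mathcal N_n+\tau_n(k+1,k+\ell)$. The result follows from Lemma \ref{lem:string}, Lemma \ref{lem:coarse} and Proposition \ref{prop:depth}.
\end{proof}

\section{Iterated germs and transience}\label{s:germs}

In this section $G=M_{d,m}$ and $S=S_d$, with $d\ge2$ and $m\ge3$.

\subsection{The lamp configurations}

Let $\Omega$ be the set of infinite words with finite support, and let $\Omega^\times$ be the subset of those with a non-zero first letter. The group $G$ preserves $\Omega$.

For $g\in G$ and $u\in\Omega$, the sections of $g$ at long prefixes of $u$ are all equal to one element $g_u\in G\cap\Gamma$, the \emph{germ} of $g$ at $u$. For generators this follows from \eqref{eq:sections}. It passes to products, with $(gh)_u=g_{hu}h_u$. Consequently $G$ acts on $Y_j=\Omega\times(\Omega^\times)^{j-1}$ by
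\[
g(u_1,\dots,u_j)=\big(gu_1,\ g_{u_1}u_2,\ (g_{u_1})_{u_2}u_3,\ \dots\big).
\]
A generator acts on a tuple as it acts on the concatenation of long prefixes of its entries. Put $o_j=(0^\infty,10^\infty,\dots,10^\infty)\in Y_j$. The projection $Y_d\to Y_2$ is equivariant and sends $o_d$ to $o_2$.

Let $Y=Go_d$. For $y=(u_1,\dots,u_d)\in Y$, set
\[
c(g,y)=(\cdots(g_{u_1})_{u_2}\cdots)_{u_d}\in G .
\]
Then $c(gh,y)=c(g,hy)c(h,y)$. Hence $G$ acts on the space $(G/K)^Y$ of \emph{lamp configurations} by
\[
(g\Phi)(y)=c(g,g^{-1}y)\,\Phi(g^{-1}y).
\]
Let $\Phi_0$ be the constant configuration $K$, and let $\Sigma(g)=\{y\in Y:(g\Phi_0)(y)\ne K\}$.

\begin{lem}\label{lem:config}
We have $|\Sigma(g)|\le m^d|g|$ for all $g\in G$. No lamp configuration is fixed by $G$.
\end{lem}
\begin{proof}
By \eqref{eq:sections}, if $s\in S$ and $y$ has at least $d$ non-zero letters in total, then $c(s,y)\in K$. There are at most $(m-1)^{d-1}$ other points $y$. Since $\Sigma(gh)\subseteq\Sigma(g)\cup g\Sigma(h)$, the first assertion follows.

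The generators $\lambda_{1^{d-1}a,\sigma}$ with $|a|\in\{1,2\}$ and the generators $\beta_{1^{d-1},\rho}$ fix $o_d$. Their values under the homomorphism $c(\cdot,o_d)$, defined on the stabilizer of $o_d$, are $\lambda_{a,\sigma}$ and $\beta_{\varnothing,\rho}$. These generate a group that contains $K$ strictly, since $\lambda_{11,\sigma}\notin K$ for $\sigma\ne e$. If $\Phi$ were fixed by $G$, this group would fix the coset $\Phi(o_d)$. It would then lie in a conjugate of the finite group $K$, which is impossible.
\end{proof}

\subsection{Resistance estimates}

Let $\mathcal H$ be a finite graph and $\eta$ a signed measure of total mass zero on its vertices. Denote by $\|\eta\|_{\mathcal H}$ the least constant, possibly infinite, such that
\[
|\eta(f)|\le\|\eta\|_{\mathcal H}\Big(\sum_{\{x,x'\}\text{ edge}}(f(x)-f(x'))^2\Big)^{1/2}\qquad\text{for all }f.
\]
This quantity is homogeneous and satisfies the triangle inequality. Suppose that $\mathcal H'$ contains disjoint copies of $\mathcal H$, indexed by the support of a probability measure $\alpha$. Then Cauchy--Schwarz gives
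\begin{equation}\label{eq:parallel}
\|\eta\otimes\alpha\|_{\mathcal H'}\le\|\eta\|_{\mathcal H}\,\|\alpha\|_2 .
\end{equation}
We use this with the two factors in either order.

Let $\mathcal B_n\subseteq\mathcal G_n$ be the Schreier graphs of $S_0$ and $S_2$ on $X^n$, without loops or multiple edges. Since a generator changes at most one letter, $\mathcal G_{k+n}$ contains $\mathcal G_k\times\{z\}$ for every $z\in X^n$. By \eqref{eq:sections}, it also contains $\{u\}\times\mathcal B_n$ whenever $u\in X^k$ has depth $k$ and exactly two non-zero letters.

A probability measure on $X^n$ is \emph{radial} if the mass of a word depends only on its support. Let $\pi$ be the uniform measure on $X$, write $\pi^n$ for its $n$-th tensor power, and put
\[
\eta_n=\pi^n\otimes(\delta_0-\pi).
\]
This is a difference of two radial measures on $X^{n+1}$.

\begin{lem}\label{lem:bounded}
For $\ell\ge0$ we have $\|\eta_\ell\|_{\mathcal B_{\ell+1}}\le2m^{\ell/5}$.
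\end{lem}
\begin{proof}
Let $n=\ell+1$ and $q=m-1$. On subsets $P\subseteq\{1,\dots,n\}$ consider two moves: add or remove $1$, and add or remove $\min P+1$ (when $P\neq\varnothing$ and $\min P<n$). They connect all subsets. Indeed, for $n\ge2$ the sets containing $n$ are connected by induction, so are those not containing $n$, and $\{n-1\}$ is adjacent to $\{n-1,n\}$.

Let $\bar f(P)$ be the mean of $f$ over the $q^{|P|}$ words with support $P$. Consider a move between $P$ and $P'=P\cup\{i\}$. Each word with support $P'$ is joined in $\mathcal B_n$ to the word obtained by setting its $i$-th letter to $0$. Hence $|\bar f(P')-\bar f(P)|$ is at most $q^{-|P'|/2}$ times the $\ell^2$-norm of the gradient of $f$ on these edges.

Different moves use different edges, and each $P'$ takes part in at most two moves. Summing over all moves and applying Cauchy--Schwarz, we bound $\max\bar f-\min\bar f$ and obtain
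\[
\|\eta_\ell\|_{\mathcal B_n}^2\le2\sum_{P'}q^{-|P'|}=2(1+1/q)^{\ell+1}\le3\,(3/2)^\ell.
\]
Finally, $(3/2)^5<9\le m^2$.
\end{proof}

\begin{lem}\label{lem:radial}
There is $C=C(m)$ such that $\|\alpha-\alpha'\|_{\mathcal G_k}\le Ck$ for all $k\geq1$ and all radial measures $\alpha,\alpha'$ on $X^k$.
\end{lem}
\begin{proof}
Let $e_n=\|\eta_n\|_{\mathcal G_{n+1}}$, which is finite by Lemma \ref{lem:bounded}, and let $D_k=e_0+\dots+e_{k-1}$. We first show that
\begin{equation}\label{eq:radial}
\|\alpha-\pi^k\|_{\mathcal G_k}\le D_k\qquad\text{for every radial }\alpha.
\end{equation}
By convexity we may take $\alpha=\alpha_1\otimes\dots\otimes\alpha_k$, where each $\alpha_i$ is $\delta_0$ or the uniform measure on $X\setminus\{0\}$. Then $\alpha_i-\pi$ equals $\delta_0-\pi$ or $-(\delta_0-\pi)/(m-1)$. By \eqref{eq:parallel}, the $i$-th term of
\[
\alpha-\pi^k=\sum_{i=1}^k\pi^{i-1}\otimes(\alpha_i-\pi)\otimes\alpha_{i+1}\otimes\dots\otimes\alpha_k
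\]
has norm at most $e_{i-1}$. This proves \eqref{eq:radial}.

It remains to show that $D_n=O(n)$. For $k\ge2$, let $\nu$ be uniform on the words in $X^k$ of depth $k$ with exactly two non-zero letters. It is radial, and $\|\nu\|_2\le k^{-1/2}$. Write
\[
\eta_{k+\ell}=(\pi^k-\nu)\otimes\pi^\ell\otimes\delta_0\;+\;\nu\otimes\eta_\ell\;+\;(\nu-\pi^k)\otimes\pi^{\ell+1}.
\]
Apply \eqref{eq:parallel} with copies of $\mathcal G_k$ to the outer terms, and with copies of $\mathcal B_{\ell+1}$ to the middle one. This gives
\[
e_{k+\ell}\le2D_k\,m^{-\ell/2}+2m^{\ell/5}k^{-1/2}.
\]
For large $n$, take the least $\ell$ with $m^\ell\ge n^{9/4}$, and $k=n-\ell\ge n/2$. The last term is then $O(n^{9/20-1/2})$, so
\[
D_{n+1}\le(1+2n^{-9/8})D_n+C .
\]
Since $\prod_n(1+2n^{-9/8})$ converges, $D_n=O(n)$.
\end{proof}

\subsection{Transience}

\begin{prop}\label{prop:hardy}
For each $y\in Go_2$ there is $C_y$ such that $f(y)^2\le C_y\,\En(f)$ for all $f\in\ell^2(Y_2)$.
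\end{prop}
\begin{proof}
By summing along a path in the Schreier graph, it suffices to treat $y=o_2$. Let $\omega_\ell$ be the law of $(0^\infty,1z0^\infty)$ for $z$ uniform in $X^\ell$. Then $\omega_0(f)=f(o_2)$, and $|\omega_\ell(f)|\le m^{-\ell/2}\|f\|_2\to0$.

Given $\ell$, put $k=\lceil m^{4\ell/9}\rceil$. Identify $(u,z)\in X^k\times X^{\ell+1}$ with $(u0^\infty,1z0^\infty)\in Y_2$. The Schreier graph of $Y_2$ contains $\mathcal G_k\times\{z\}$ for every $z$. If $u$ has a single non-zero letter $a$, it also contains $\{u\}\times\mathcal B_{\ell+1}$. Indeed, the generators $\lambda_{a1,\sigma}$, $\lambda_{a1x,\sigma}$ and $\beta_{a1,\rho}$ lie in $S_2$, fix $u0^\infty$, and act on $z0^\infty$ as $\lambda_{\varnothing,\sigma}$, $\lambda_{x,\sigma}$ and $\beta_{\varnothing,\rho}$.

Let $\nu'$ be uniform on these words $u$. It is radial, and $\|\nu'\|_2\le k^{-1/2}$. We have
\[
\omega_\ell-\omega_{\ell+1}=(\delta_{0^k}-\nu')\otimes\pi^\ell\otimes\delta_0\;+\;\nu'\otimes\eta_\ell\;+\;(\nu'-\delta_{0^k})\otimes\pi^{\ell+1}.
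\]
By \eqref{eq:parallel} and Lemmas \ref{lem:bounded} and \ref{lem:radial},
\begin{align*}
|\omega_\ell(f)-\omega_{\ell+1}(f)|&\le\big(2Ck\,m^{-\ell/2}+2m^{\ell/5}k^{-1/2}\big)\En(f)^{1/2}\\
&\le C'\big(m^{-\ell/18}+m^{-\ell/45}\big)\En(f)^{1/2}.
\end{align*}
Summing over $\ell\geq0$ finishes the proof.
\end{proof}

We pass to arbitrary adapted measures by the comparison argument of \cite{BLP}. It is used for the same purpose in \cite{Kai,Sta}.

\begin{lem}\label{lem:green}
Let $\mu$ be adapted, and let $\mathbf G(y,y')=\sum_{n\ge0}\mathbb P(w_n^{-1}y=y')$. Then $\mathbf G(y,y')\le\mathbf G(y,y)<\infty$ for all $y,y'\in Y$.
\end{lem}
\begin{proof}
The Markov chain $w_n^{-1}y$ is doubly stochastic. So $\mathbf G(y,y')$ is the expected number of visits to $y$ by the transposed chain started at $y'$. This is largest when $y'=y$.

For finiteness, it suffices to show that the projected chain on $Go_2$ is transient. Let $P$ be its transition operator, let $y\in Go_2$, and put $f=\sum_nt^nP^n\delta_y\in\ell^2$ for $1/2\le t<1$. Then
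\[
f(y)=\langle f,(1-tP)f\rangle\ge t\langle f,(1-P)f\rangle\ge\frac14\sum_g\mu(g)\|gf-f\|_2^2 .
\]
Every generator is a product of elements of the support of $\mu$ and their inverses. So the last expression is at least $\varepsilon\En(f)$, for some $\varepsilon=\varepsilon(\mu)>0$. Proposition \ref{prop:hardy} now gives $f(y)\le C_y/\varepsilon$. Let $t\to1$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Theorem \ref{thm:embed} we may regard $\mu$ as a measure on some $M_{1,m}$. It is still symmetric with a finite second moment, and Sections \ref{s:coarse} and \ref{s:lamps} do not require it to be adapted. Lemma \ref{lem:pin}, Lemma \ref{lem:coarse} and Proposition \ref{prop:lamps} give
\[
H(w_n)=H(\gamma_n)\le H(\mathcal P_n)+H(\Lambda_n)\le C\Big(m^{k+\ell}+\frac{nm^\ell}{k}+\frac n\ell\Big)
\]
for all $k\ge2$ and $\ell\ge3$. For large $n$, take $k=\lfloor\frac12\log_mn\rfloor$ and $\ell=\lfloor\frac12\log_mk\rfloor$. The three terms are at most $\sqrt{nk}$, $n/\sqrt k$ and $O(n/\log\log n)$. The Liouville property follows from \eqref{eq:criterion}.
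\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
Put $\Phi_n=w_n\Phi_0$ and fix $y\in Y$. We have $\Phi_{n+1}(y)\ne\Phi_n(y)$ only if $w_n^{-1}y\in\Sigma(g_{n+1})$. By Lemmas \ref{lem:config} and \ref{lem:green}, the expected number of such $n$ is
\[
\sum_g\mu(g)\sum_{y'\in\Sigma(g)}\mathbf G(y,y')\le m^d\,\mathbf G(y,y)\sum_g\mu(g)|g|<\infty .
\]
Hence $\Phi_n$ almost surely stabilizes at every point of the countable set $Y$. The limit configuration $\Phi_\infty$ is a shift-invariant function of the sample path. Moreover $\Phi_\infty=g_1\Phi_\infty'$, where $\Phi_\infty'$ is the limit for the increments $g_2,g_3,\dots$.

If the Poisson boundary were trivial, then $\Phi_\infty$ and $\Phi'_\infty$ would almost surely equal one deterministic configuration. It would be fixed by the support of $\mu$, and hence by $G$. This contradicts Lemma \ref{lem:config}.
\end{proof}

Corollary \ref{cor:threshold} follows by combining the two theorems.

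\end{document}
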